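\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Standing}{Standing Assumption}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]
\newtheorem{Example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Nc}{\mathcal N}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\allowdisplaybreaks

\title{Degenerate viscous Hamilton--Jacobi equations\\ without convexity: a nonlinear H\"ormander theorem}
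\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the degenerate diffusions that prevent singularities in Hamilton--Jacobi equations. Lipschitz viscosity solutions are smooth for every smooth Hamiltonian of the full gradient, convex or not, if and only if the diffusion vector fields and their first Lie brackets span the space at every point. For an arbitrarily degenerate diffusion, smooth data give global smooth solutions as soon as the nonlinearity acts along these fields and brackets. This weakens the structure condition of the theory of backward stochastic differential equations, and no longer bracket can be allowed. The proof rests on an entropy estimate for Brownian motion with an arbitrary bounded adapted drift in its L\'evy area.
\end{abstract}

\section{Introduction}

Let $T>0$ and let $d,m,\ell$ be positive integers. We study the viscous Hamilton--Jacobi equation
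\begin{equation}\label{HJ}
\begin{cases}
-\partial_tu-\Lc u+F\big(t,x,u,\varrho^\top(x)Du\big)=0,&(t,x)\in(0,T)\times\R^d,\\
u(T,x)=g(x),&x\in\R^d,
\end{cases}
\end{equation}
where $D$ is the gradient in $x$ and $\Lc=\frac12\tr(\sigma\sigma^\top D^2)+b\cdot D$. The coefficients $b,\sigma,\varrho$ are functions of $x$ with values in $\R^d$, $\R^{d\times m}$ and $\R^{d\times\ell}$. In a control problem or a game, $\sigma$ gives the directions of the noise and $\varrho$ those of the controls.

Under the structure condition $\varrho=\sigma$, equation \eqref{HJ} is represented by a backward stochastic differential equation (BSDE). Pardoux and Peng \cite{PP} proved in this way that smooth data give a classical solution, however degenerate $\sigma$ is. Cosso, Pham and Xing \cite{CPX} dispensed with the structure condition, for $F$ convex in the gradient, by means of a constrained BSDE. They obtain a viscosity solution, and nothing better holds in general, since $\sigma=0$ is allowed. Our aim is to find out for which pairs $(\sigma,\varrho)$ the solution is classical.

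We identify vector fields with first-order operators. Let $V_1,\dots,V_m$ be the columns $\sigma_1,\dots,\sigma_m$ of $\sigma$, and write $\Lc=\frac12\sum_iV_i^2+V_0$. The answer is expressed through
\[
V_{ij}=[V_i,V_j],\qquad \Dc(x)=\operatorname{span}\{V_i(x),\,V_{ij}(x):1\le i,j\le m\}.
\]
Roughly speaking, the solution is always smooth exactly when the columns of $\varrho$ lie in $\Dc$. We denote by $C_b^\infty$ the bounded smooth functions with bounded derivatives of all orders. The following assumption holds throughout, except in local statements.

\begin{Standing}\label{SA}
\textup{(i)} $b,\sigma,\varrho\in C_b^\infty$.

\textup{(ii)} The data $(T,F,g)$ are \emph{admissible}. This means that $g\in C_b^\infty$, that $F(t,x,y,z)$ is $C_b^\infty$ on each set where $(y,z)$ is bounded, and that $|F_y|+|F_z|\le C$ and $|F_x|\le C(1+|y|+|z|)$.
\end{Standing}

Under this assumption the comparison principle holds, and \eqref{HJ} has a unique bounded continuous viscosity solution, which is Lipschitz in $x$; see \cite{CIL,FS}.

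\begin{Remark}[Earlier work]
\textbf{1.} To our knowledge, the regularity theory for degenerate equations of the form \eqref{HJ} with general large data assumes that the nonlinearity sees only $\sigma^\top Du$. This is so in \cite{PP}, in Crisan and Delarue \cite{CD}, and in the subelliptic results of Xu \cite{Xu92} and Mannucci, Marchi and Mendico \cite{MMM}. Without this assumption, viscosity solutions are constructed in \cite{DL,CPX}, and Federico, Ferrari and Rosestolato \cite{FFR} prove differentiability along the range of $\sigma$ for semiconvex value functions. Nonlinear versions of H\"ormander's theorem \cite{H67}, such as \cite{Xu85}, start from a solution that already has several derivatives, so they do not address the appearance of singularities.

\textbf{2.} A bracket direction scales like time. If $F$ depends on $V_{ij}u$, the nonlinearity therefore has the same order as $\Lc$, and it can be handled neither as a perturbation nor by Girsanov's theorem. The closest analogue is the Hamilton--Jacobi equation with fractional diffusion $(-\Delta)^{s}$. There Silvestre \cite{Sil} proved $C^{1,\alpha}$ regularity for $s=1/2$, while singularities form for $s<1/2$ \cite{KNS}. His argument relies on nonlocality, which is absent here.
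\end{Remark}

The next two examples illustrate the theorems below.

\begin{Example}[Generalized KPZ equation with degenerate viscosity]
On $\R^3$ take $V_1=\partial_1-\frac12x_2\partial_3$, $V_2=\partial_2+\frac12x_1\partial_3$ and $V_0=0$. For every smooth $H$, of any growth, all locally Lipschitz viscosity solutions of $\partial_tu+\Lc u=H(\partial_1u,\partial_2u,\partial_3u)$ are smooth. Yet $\sigma\sigma^\top$ is singular at every point.
\end{Example}

\begin{Example}[Hypoellipticity is not enough]
On $\R^2$ let $\varrho^\top Du=\partial_2u$. For $\Lc=\frac12\partial_1^2+\frac12(\sin x_1)^{2k}\partial_2^2$, smooth data always give smooth solutions if $k=1$, and do not if $k\ge2$. They do not for the kinetic operator $\Lc=\frac12\partial_1^2+\sin x_1\,\partial_2$ either. In all these cases $\partial_t+\Lc$ is hypoelliptic.
\end{Example}

Our first result requires neither convexity of $F$ nor any non-degeneracy or hypoellipticity.

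\begin{Theorem}\label{T:global}
Suppose that there are $c^i,c^{ij}\in C_b^\infty(\R^d;\R^\ell)$ such that
\begin{equation}\label{B}
\varrho^\top D=\sum_ic^i\,V_i+\sum_{i<j}c^{ij}\,V_{ij}.
\end{equation}
Then, for all admissible data, the solution of \eqref{HJ} belongs to $C_b^\infty([0,T]\times\R^d)$.
\end{Theorem}

The second result is local, and so imposes no growth condition on the coefficients or the data.

\begin{Theorem}\label{T:local}
Let $O\subset\R^{1+d}$ be open, let $b,\sigma,H$ be smooth, and suppose that $\Dc(x)=\R^d$ for $(t,x)\in O$. Let $u$ be a continuous viscosity solution of
\begin{equation}\label{HJloc}
-\partial_tu-\Lc u+H(t,x,u,Du)=0\quad\text{in }O
\end{equation}
with $Du\in L^\infty_{\rm loc}(O)$. Then $u\in C^\infty(O)$.
\end{Theorem}

In the opposite direction, one bad point suffices to create a singularity. Recall that $\partial_t+\Lc$ satisfies H\"ormander's condition at $x_0$ if the Lie algebra generated by $\partial_t+V_0,V_1,\dots,V_m$ spans $\R^{1+d}$ there.

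\begin{Theorem}\label{T:sing}
Suppose that $\operatorname{range}\varrho(x_0)\not\subset\Dc(x_0)$ for some $x_0$. Suppose also that $\partial_t+\Lc$ satisfies H\"ormander's condition at $x_0$, or that $\varrho(x_0)$ has rank $d$. Then there are admissible data, with $F$ convex in $z$, for which the solution of \eqref{HJ} is not smooth in $(0,T)\times\R^d$. If $\sigma(x_0)\ne0$, the data can be chosen so that $u$ is not differentiable at some point $(t_0,x_0)$ with $0<t_0<T$.
\end{Theorem}

\begin{Corollary}\label{C:iff}
\textup{(i)} For $\varrho=I$ the following are equivalent:
\begin{itemize}
\item[\textup{(a)}] $\Dc(x)=\R^d$ for every $x$;
\item[\textup{(b)}] for all $O$ and all smooth $H$, every continuous viscosity solution of \eqref{HJloc} with $Du\in L^\infty_{\rm loc}$ is smooth;
\item[\textup{(c)}] for all admissible data, the solution of \eqref{HJ} is smooth in $(0,T)\times\R^d$.
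\end{itemize}
\textup{(ii)} Let $b,\sigma,\varrho$ be periodic, let $\dim\Dc(x)$ be constant, and let $\partial_t+\Lc$ satisfy H\"ormander's condition everywhere. Then \textup{(c)} holds if and only if $\operatorname{range}\varrho(x)\subset\Dc(x)$ for every $x$.
\end{Corollary}

Part (i) follows from Theorems \ref{T:local} and \ref{T:sing}. Part (ii) follows from Theorems \ref{T:global} and \ref{T:sing}, because the pseudo-inverse of a smooth matrix of constant rank is smooth.

\begin{Remark}[Representation without constraint]
Assume \eqref{B}, and let $dX=b(X)ds+\sigma(X)dW$ be the uncontrolled diffusion. Put $Y_s=u(s,X_s)$, $Z^i_s=V_iu(s,X_s)$ and $\Gamma^{ij}_s=V_iV_ju(s,X_s)$. By Theorem \ref{T:global} and It\^o's formula, $d\langle Z^j,W^i\rangle=\Gamma^{ij}ds$ and
\[
Y_s=g(X_T)-\int_s^TF\Big(r,X_r,Y_r,\sum_ic^i(X_r)Z^i_r+\sum_{i<j}c^{ij}(X_r)(\Gamma_r^{ij}-\Gamma_r^{ji})\Big)dr-\int_s^TZ_r\,dW_r .
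\]
The randomization, the constraint and the increasing process of \cite{CPX} are thus not needed. Instead the generator depends on $\Gamma$, as in \cite{CSTV}, but only through its antisymmetric part.
\end{Remark}

\begin{Remark}[Scope]
By truncation, Theorem \ref{T:global} covers superlinear $F$ whenever the solution is bounded and Lipschitz in $x$. This is the case, for instance, if $\varrho$ is constant and $F=F_0(z)-f(t,x)$ with $f\in C_b^\infty$. Likewise, $F$ in Theorem \ref{T:sing} can be made superlinear by adding a convex function of $z$ that vanishes on a large ball. We do not prove Lipschitz bounds under the general growth assumptions of \cite{CPX}. Also, when $\dim\Dc$ varies and $\varrho$ is degenerate, \eqref{B} is stronger than the pointwise inclusion, and we do not treat the cases in between.
\end{Remark}

Section \ref{S:area} contains the probabilistic estimates. Theorems \ref{T:global} and \ref{T:local} are proved in Section \ref{S:reg}, and Theorem \ref{T:sing} in Section \ref{S:sing}.

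\section{Brownian motion with a drift in its L\'evy area}\label{S:area}

Adding a zero column to $\sigma$ if necessary, we assume that $m\ge2$. Put $n=m(m-1)/2$. Let $\G=\R^m\times\R^n$ be the group with product
\[
(w,a)(w',a')=\big(w+w',\,a+a'+\tfrac12w\wedge w'\big),\qquad (w\wedge w')^{ij}=w^iw'^j-w^jw'^i\quad(i<j).
\]
Lebesgue measure is invariant under left and right translations. The left-invariant fields
\[
\hat V_k=\partial_{w^k}+\tfrac12\sum_{i<k}w^i\partial_{a^{ik}}-\tfrac12\sum_{i>k}w^i\partial_{a^{ki}}
\]
satisfy $[\hat V_i,\hat V_j]=\partial_{a^{ij}}$ for $i<j$.

Fix $M\ge0$. Let $W$ be an $m$-dimensional Brownian motion in some filtration, let $\beta$ be any progressively measurable $\R^n$-valued process with $|\beta|\le M$, and set
\[
A_t=\frac12\int_0^tW_s\wedge dW_s+\int_0^t\beta_s\,ds .
\]
In this section, constants depend only on $m$ and $M$ unless stated otherwise.

\subsection{An occupation estimate}

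The drift $\beta$ cannot be removed by a change of measure. Nevertheless, the following estimate of Krylov type holds for every $M$.

\begin{Proposition}\label{P:occ}
For every Borel set $E\subset[1,2]\times\G$ with $|E|\le1/2$,
\[
\E\int_1^21_E(t,W_t,A_t)\,dt\le\frac{C}{\log(1/|E|)} .
\]
\end{Proposition}

The underlying idea is that a bounded coefficient can oscillate at only a limited number of scales. Its qualitative form appears in De Philippis and Rindler \cite{DPR}. Quantitative versions based on Gaussian smoothing are used by Hao and Zhang \cite{HZ} for kinetic processes with rough diffusion matrix, and by De Philippis, Gennaioli, Pigati and Rindler \cite{DGPR} for measures satisfying a first-order equation. Here we smooth only the area variable, using the Poisson kernel, and exploit a Jacobian structure.

\begin{proof}
\textbf{Step 1: regularization.} Let $\varphi$ be the centred Gaussian density on $\G$ with covariance $\epsilon I$, $\epsilon\le1$. Write $g_t=(W_t,A_t)$ and
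\[
\mu^0(t,g)=\E\,\varphi(gg_t^{-1}),\qquad J^0(t,g)=\E\big[\beta_t\,\varphi(gg_t^{-1})\big].
\]
These are Schwartz functions of $g$. The first is the density of $\zeta g_t$, where $\zeta$ is an independent variable with density $\varphi$. Let $P_y$, $y>0$, be the Poisson kernel on $\R^n$. Define, by convolution in $a$,
\[
\mu=P_y*\mu^0,\qquad J=P_y*J^0,\qquad\bar\beta=J/\mu .
\]
Then $|\bar\beta|\le M$, and $\mu,J$ are harmonic in $(a,y)$. The convolution commutes with the $\hat V_i$, so It\^o's formula gives, for almost every $t$,
\begin{equation}\label{FP}
\partial_t\mu=\tfrac12\sum_i\hat V_i^2\mu-\dv_a(\bar\beta\mu).
\end{equation}
For fixed $\epsilon$ and $y$, the functions $\mu,J$ and their derivatives in $(w,a,y)$ are $O((1+|w|)^{-k}(1+|a|)^{-n-1})$ for every $k$, and $\log\mu=O(1+|w|^2+\log(1+|a|))$. This justifies the integrations by parts below.

Write $\nabla=(\nabla_a,\partial_y)$. From now on, constants are independent of $\epsilon$ and $y$. For $t\in[1,2]$ and $y\le1$,
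\begin{equation}\label{basic}
|\nabla\mu|\le C\mu/y,\qquad|\nabla\bar\beta|\le C/y,\qquad\mu\le Cy^{-n},\qquad\int_\G\mu\log^-\mu\le C.
\end{equation}
The first two bounds follow from $|\nabla P_y|\le CP_y/y$. The third holds because the $w$-marginal of $\mu^0$ is a Gaussian of variance at least one. The last follows from $\mu\log^-\mu\le\mu\log(1/\omega)+\omega$ with $\omega=(2+|g|)^{-m-n-1}$, since $\mu$ has a bounded logarithmic moment.

\textbf{Step 2: two square functions.} Let $\langle\cdot\rangle$ denote integration over $[1,2]\times\G$. Consider the following functions of $y$:
\[
S=\langle\mu\log\mu\rangle,\qquad I=\langle|\nabla\mu|^2/\mu\rangle,\qquad B=\langle\mu|\nabla\bar\beta|^2\rangle,\qquad \Xi=\langle\mu\dv_a\bar\beta\rangle .
\]
Since $\mu$ and $\mu\bar\beta$ are harmonic,
\[
\Delta_{a,y}(\mu\log\mu)=|\nabla\mu|^2/\mu,\qquad\Delta_{a,y}(\mu|\bar\beta|^2)=2\mu|\nabla\bar\beta|^2 .
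\]
Thus $S''=I$ and $\langle\mu|\bar\beta|^2\rangle''=2B$. By \eqref{basic}, the functions $S$ and $\langle\mu|\bar\beta|^2\rangle$ and their first derivatives are bounded at $y=1$. Taylor's formula at $y=1$ therefore gives
\begin{equation}\label{square}
\int_0^1yB\,dy\le C,\qquad\sup_{y\le1}S(y)\le C+\mathcal I,\qquad\text{where }\mathcal I=\int_0^1yI\,dy .
\end{equation}
It also shows that $\mathcal I<\infty$, because $S\le\log\|\varphi\|_\infty$. We must bound $\mathcal I$ independently of $\epsilon$.

\textbf{Step 3: the bracket.} Fix $y$ and let $f=\sqrt{\mu}$ at height $y$. Multiply \eqref{FP} by $\log\mu$ and integrate. Using \eqref{basic} at $t=1$ and $t=2$, we get
\begin{equation}\label{ent}
2\langle|\hat Vf|^2\rangle\le-\Xi(y)+C+n|\log y| .
\end{equation}
Take the Fourier transform in $a$, with dual variable $\lambda$, and pair the identity $[\hat V_i,\hat V_j]\hat f=\mathrm i\lambda^{ij}\hat f$ with $\hat f$ in $L^2(dw)$. This gives $|\lambda^{ij}|\,\|\hat f\|^2\le2\|\hat V_i\hat f\|\,\|\hat V_j\hat f\|$. Since $1-e^{-2y|\lambda|}\le2y|\lambda|$, it follows that
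\begin{equation}\label{sub}
\langle f^2-(P_y*f)^2\rangle\le Cy\,\langle|\hat Vf|^2\rangle .
\end{equation}
(One proves this first for compactly supported functions, and then removes a cutoff.)

At height $2y$ we have $\mu=P_y*f^2$ and $\nabla\mu=(\nabla P_y)*f^2$, and $\nabla P_y$ has integral zero. Put $\bar f=P_y*f(a)$. By the Cauchy--Schwarz inequality, at height $2y$,
\[
|\nabla\mu|\le\frac Cy\int P_y(a-a')\,|f^2(a')-\bar f^2|\,da'\le\frac Cy\,\big(P_y*f^2-\bar f^2\big)^{1/2}\mu^{1/2}.
\]
Together with \eqref{sub}, this yields
\begin{equation}\label{Iy}
yI(2y)\le C\langle|\hat Vf|^2\rangle .
\end{equation}

\textbf{Step 4: conclusion.} The second derivatives of $\bar\beta$ in $\Xi'$ disappear after an integration by parts in $a$:
\[
\Xi'=\big\langle\partial_y\mu\,\dv_a\bar\beta-\nabla_a\mu\cdot\partial_y\bar\beta\big\rangle,\qquad\text{so}\qquad|\Xi'|\le C\sqrt{IB}.
\]
Also $|y\Xi|\le C$ by \eqref{basic}. Integrating by parts in $y$ and using \eqref{square}, we obtain, for $0<y_0<1/2$,
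\[
\Big|\int_{y_0}^{1/2}\Xi\,dy\Big|\le C+\int_0^1y|\Xi'|\,dy\le C+C\sqrt{\mathcal I}.
\]
By \eqref{ent} and \eqref{Iy}, $\mathcal I\le C+C\sqrt{\mathcal I}$. Hence $\mathcal I\le C$ and $\langle\mu\log^+\mu\rangle\le C$. Splitting $E$ according to whether $\mu\le|E|^{-1/2}$, we find $\int_E\mu\le C/\log(1/|E|)$. Letting $y,\epsilon\to0$ proves the claim for open sets. Outer regularity gives the general case.
\end{proof}

\subsection{Hitting probabilities}

We work in the product group $\R\times\G$, with dilations $\delta_r(\tau,w,a)=(r^2\tau,rw,r^2a)$ and a left-invariant homogeneous distance. Put
\[
B_1=\{|w|\le1,\ |a|\le1\},\qquad Q_r=\delta_r([0,1]\times B_1).
\]
An \emph{$M$-process from $z$} is a process $\xi_t=z\cdot(t,W_t,A_t)$ with $(W,A)$ as above. This class is stable under left translation, under dilation with the corresponding change of time, and under restarting at a stopping time conditionally on the past.

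\begin{Proposition}\label{P:hit}
There are $R>1$, $p_0>0$ and a compact set $K_*\subset Q_R$ of positive measure with the following property. If $E\subset K_*$ is closed and $|E|\ge|K_*|/2$, then every $M$-process from a point of $Q_1$ visits $E$ before leaving $Q_R$ with probability at least $p_0$.
\end{Proposition}

\begin{proof}
We follow the growth argument of Krylov and Safonov \cite{KS}. For compact $E$, let $h_E(z)$ be the infimum, over $M$-processes from $z$, of the probability of visiting $E$. By restarting, if $h_E\ge c$ on a compact set $E'$, then $h_E\ge c\,h_{E'}$ everywhere.

\textbf{Step 1: balls.} For each $L\ge1$ there is $c_L>0$ such that
\[
\P\big(|(W_t,A_t)-g|\le1/L\big)\ge c_L\qquad\text{for }|g|\le L,\ \ 1/L\le t\le L .
\]
Indeed, let $\epsilon=1/(2L(M+1))$. At time $t-\epsilon$ the process lies in a fixed compact set with probability at least $1/2$. Its last increment is that of the driftless process, multiplied by a central element of size at most $1/(2L)$. The driftless increment is independent of the past and has full support in $\G$. The bound follows by compactness.

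\textbf{Step 2: almost full sets.} Let $K=[-1,0]\times B_1$. By Step 1, an $M$-process from $\{-2\}\times B_1$ spends an expected time at least $c$ in $K$. By Proposition \ref{P:occ}, there is $\eta\in(0,1)$ such that the expected time in $K\setminus E$ is at most $c/2$ whenever $|K\setminus E|\le\eta|K|$. Using Step 1 again to reach $\{-2\}\times B_1$, we obtain, for each compact $Z\subset\{\tau\le-3\}$,
\begin{equation}\label{full}
|K\setminus E|\le\eta|K|\quad\Longrightarrow\quad h_E\ge c_Z>0\ \text{ on }Z.
\end{equation}
Call $K_r(z)=z\cdot\delta_rK$ \emph{full} for $E$ if $|K_r(z)\setminus E|\le\eta|K_r(z)|$.

\textbf{Step 3: growth.} Fix $N\ge2$ with $3/N^2\le\eta/2$. Let $E$ be compact, and suppose that no $K_r(z)$ with $z\in E$ and $r\ge r_0$ is full.

At a density point $z$ of $E$, all small $K_r(z)$ are full. Taking a full radius $r<r_0$ larger than half the supremum of such radii, we find that $K_r(z)$ is full and $K_{Nr}(z)$ is not. Put $L(z)=z\cdot\delta_r(\delta_NK\cap\{\tau\le-3\})$. By \eqref{full}, $h_E\ge c$ on $L(z)$. By the choice of $N$,
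\[
|L(z)\setminus E|\ge\tfrac\eta2|K_{Nr}(z)| .
\]
The set $K_{Nr}(z)$ lies in a ball of comparable volume centred at $z$. By Vitali's lemma, finitely many of these sets are disjoint and have total measure at least $c|E|$. Adding the corresponding $L(z)$ to $E$ produces a compact set $E'$ within distance $C_1r_0$ of $E$, such that
\[
|E'|\ge(1+c_1)|E|,\qquad h_E\ge c_1\ \text{ on }E'.
\]
The constants $c_1\in(0,1)$ and $C_1$ do not depend on $r_0$.

\textbf{Step 4: iteration.} Let $U$ be the closed $1$-neighbourhood of $K$. Choose $k$ with $(1+c_1)^k|K|/2>|U|$, and put $r_0=1/(C_1k)$. Start from a closed $E\subset K$ with $|E|\ge|K|/2$. Step 3 cannot be applied $k$ times in a row. Hence we reach a compact set $E'\subset U$, with $h_E\ge c_1^k$ on $E'$, for which some $K_r(z)$ with $z\in U$ and $r\ge r_0$ is full. Since $|E'|\le|U|$, we also have $r\le C$.

For a sufficiently large constant $\tau_0$, \eqref{full} now gives $h_E\ge2p_0>0$ on $(-\tau_0,0,0)\cdot Q_1$. Set $K_*=(\tau_0,0,0)\cdot K$. Finally, take $R$ so large that $K_*\subset Q_R$ and that an $M$-process from $Q_1$ leaves $Q_R$ by time $\tau_0$ with probability at most $p_0$.
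\end{proof}

\section{Smoothness under the bracket condition}\label{S:reg}

We write $Vw=(V_iw)_{1\le i\le m}$. If $\Ac$ is the sum of $\partial_t+\Lc$ and a vector field, and $w$ is a smooth vector-valued function, then
\begin{equation}\label{carre}
\Ac|w|^2=|Vw|^2+2w\cdot\Ac w .
\end{equation}
We shall also use the identity $[Z,V_i^2]=2V_i[Z,V_i]+[[Z,V_i],V_i]$ for a vector field $Z$.

\subsection{The differentiated equation}

For $\epsilon\in(0,1]$, add to $\sigma$ the $d$ columns of $\sqrt\epsilon I$. The resulting uniformly parabolic problem has a solution $u^\epsilon\in C_b^\infty$ \cite{LSU}, and $u^\epsilon\to u$ locally uniformly \cite{CIL}. The next lemma is standard and does not use \eqref{B}.

\begin{Lemma}\label{L:std}
The following hold uniformly in $\epsilon$. The functions $u^\epsilon$ and $Du^\epsilon$ are bounded. There is $\tau_*>0$ such that $D^2u^\epsilon$ is bounded on $[T-\tau_*,T]\times\R^d$. A bound for $D^2u^\epsilon$ on $[t,T]\times\R^d$ implies bounds there for all derivatives.
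\end{Lemma}

\begin{proof}
The bound for $u^\epsilon$ follows by comparison. Let $\Ac'=\partial_t+\Lc-F_z\cdot\varrho^\top D$ be the linearized operator. Differentiating the equation $k$ times gives
\[
|\Ac'D^ku^\epsilon|\le C\big(|VD^ku^\epsilon|+|D^ku^\epsilon|+1\big),
\]
with an additional term $C|D^2u^\epsilon|^2$ when $k=2$. The constant depends on bounds for the derivatives of order less than $k$. By \eqref{carre}, $\Ac'|D^ku^\epsilon|^2\ge-C(1+|D^ku^\epsilon|^2)$ for $k\ne2$. For $k=2$ the square on the right is replaced by a cube. The maximum principle gives the bounds in $x$, and the equation gives those in $t$.
\end{proof}

Now assume \eqref{B}, which remains true after adding columns to $\sigma$. Let $u$ be a smooth solution and $k\ge1$. The same differentiation shows that $v=(u,Du,\dots,D^ku)$ solves a system
\begin{equation}\label{S}
\Ac v+\sum_iC^i(t,x,v)V_iv+c(t,x,v)=0,\qquad \Ac=\partial_t+\Lc+\sum_{i<j}\beta^{ij}(t,x,v)V_{ij},
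\end{equation}
with smooth coefficients. Here $\beta^{ij}=-F_z\cdot c^{ij}$ is scalar, and $C^i$ is the sum of $-(F_z\cdot c^i)I$ and a matrix depending only on $x$.

We consider an arbitrary smooth solution of a system of the form \eqref{S}, and put
\[
p=(V_iv)_i,\qquad q=(V_{ij}v)_{i<j},\qquad s=Dv .
\]
On the region under consideration we suppose that
\[
|v|\le K,\qquad|s|\le\Lambda,\qquad1+|p|+|q|\le\kappa,\qquad\text{where }\Lambda\ge1 .
\]
One can always take $\kappa=C\Lambda$. Constants may depend on the dimensions, on $K$, and on bounds for finitely many derivatives of the coefficients for $|v|\le K$. They never depend on $\Lambda$ or $\kappa$.

Regard $\beta^{ij}$ and $C^i$ as functions of $(t,x)$ through $v$, and set $\Theta=|p|\sum|DC^i|+|q|\sum|D\beta^{ij}|$. Then
\begin{equation}\label{Theta}
\Theta\le C\Lambda^2\ \text{ in general},\qquad\Theta\le C(1+|p|^2+|q|^2)\ \text{ if }v=(u,Du).
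\end{equation}
The second bound holds because, by \eqref{B}, $F_z$ depends on $Du$ only through $V_iu$ and $V_{ij}u$.

The following Bernstein inequality weights the successive commutators, in the spirit of \cite{Vil,BG}.

\begin{Lemma}\label{L:bern}
There are $N,c_0>0$ with the following property. Let $|v_0|\le K$, and let a smooth function $\lambda_1(t)\ge0$ and a constant $\lambda_2>0$ satisfy $|\lambda_1'|+\kappa\lambda_1\le c_0$ and $\lambda_1^3\le c_0\lambda_2$. Then
\[
\Psi=|v-v_0|^2+\lambda_1|p|^2+N\lambda_1^2|q|^2+\lambda_2|s|^2
\]
satisfies
\[
\Ac\Psi\ge\tfrac14|p|^2+\tfrac18\lambda_1|q|^2-C\big(1+(\lambda_1^2+\lambda_2)\Lambda^2+\lambda_2\Lambda\Theta\big).
\]
\end{Lemma}

\begin{proof}
Let $Z$ be one of $V_k$, $V_{kl}$, $\partial_k$. Applying $Z$ to \eqref{S} gives
\[
|\Ac Zv|\le C\Big(|VZv|+\sum_i|V_i[Z,V_i]v|+\Lambda+|p|\sum|ZC^i|+|q|\sum|Z\beta^{ij}|\Big),
\]
and $|ZC^i|+|Z\beta^{ij}|\le C(1+|Zv|)$. We also have $|\Ac v|\le C(1+|p|)$, $|q|^2\le2|Vp|^2$ and $|Vq|\le C(|Vs|+\Lambda)$. Hence \eqref{carre} yields
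\begin{align}
\Ac|v-v_0|^2&\ge\tfrac12|p|^2-C,\label{v2}\\
\Ac|p|^2&\ge\tfrac14|q|^2-C|p|(|Vq|+\Lambda)-C\kappa|p|^2,\notag\\
\Ac|q|^2&\ge|Vq|^2-C|q|(|Vs|+\Lambda)-C\kappa|q|^2,\notag\\
\Ac|s|^2&\ge\tfrac12|Vs|^2-C\Lambda^2-C\Lambda\Theta .\notag
\end{align}
Choose $N$ so that
\[
C\lambda_1|p|(|Vq|+\Lambda)\le\tfrac18|p|^2+N\lambda_1^2(|Vq|^2+\Lambda^2).
\]
Similarly,
\[
CN\lambda_1^2|q|(|Vs|+\Lambda)\le\tfrac1{16}\lambda_1|q|^2+C'\lambda_1^3(|Vs|^2+\Lambda^2).
\]
If $c_0$ is small, then $C'\lambda_1^3\le\lambda_2/2$, and the terms containing $\kappa$ or $\lambda_1'$ are at most $\frac18|p|^2+\frac1{16}\lambda_1|q|^2$ in absolute value. Adding the four inequalities with their weights proves the lemma.
\end{proof}

\subsection{A gain along the bracket directions}

In this subsection the region is $\Cc=[t,t+\delta]\times\overline B_\delta(x)$, where $\delta=\Lambda^{-1/4}$ and $(t,x)$ is fixed.

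\begin{Proposition}\label{P:gain}
There are $C$ and $\gamma>0$ such that $|p(t,x)|+|q(t,x)|\le C\Lambda^{1-\gamma}$.
\end{Proposition}

\begin{proof}
We may assume that $\Lambda$ is large.

\textbf{Step 1: comparison with the group.} We use a second-order version of the nilpotent approximation of \cite{RS}, which needs no rank condition. Define
\[
\Phi(\tau,w,a)=x+\tau V_0(x)+\sum_iw^i\sigma_i(x)+\frac12\sum_{i,j}w^iw^j(V_i\sigma_j)(x)+\sum_{i<j}a^{ij}V_{ij}(x).
\]
A direct computation shows that, on $Q_r$,
\begin{equation}\label{Phi}
\begin{gathered}
\hat V_k\Phi=\sigma_k(x)+\sum_iw^i(V_i\sigma_k)(x)=\sigma_k(\Phi)+O(r^2),\\
\Big(\partial_\tau+\frac12\sum_k\hat V_k^2\Big)\Phi=b(x),\qquad\partial_{a^{ij}}\Phi=V_{ij}(x).
\end{gathered}
\end{equation}
Let $r\le\Lambda^{-2/5}$, so that $\Phi(Q_r)\subset B_{\delta/2}(x)$. Put $\tilde v(\tau,w,a)=v(t+\tau,\Phi(\tau,w,a))$.

For $z=(\tau_0,w_0,a_0)\in Q_r$, let $X$ be the diffusion associated with $\Ac$ and started from $(t+\tau_0,\Phi(z))$:
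\[
dX_\tau=\Big(b+\sum_{i<j}\beta^{ij}_\tau V_{ij}\Big)(X_\tau)\,d\tau+\sigma(X_\tau)\,dW_\tau .
\]
Here $\beta_\tau$, and below $v_\tau$ and $p_\tau$, denote values at $(t+\tau_0+\tau,X_\tau)$. Stop $X$ at its exit time $\theta'$ from $\Cc$, and put $\beta_\tau=0$ afterwards. Let $\xi$ be the $M$-process from $z$ built from the same $W$ and $\beta$, where $M=\sup|\beta|$.

Let $\theta$ be a stopping time not exceeding the exit time of $\xi$ from $Q_r$. In particular $\theta\le r^2$. By \eqref{Phi}, the difference $\Delta=X-\Phi(\xi)$ satisfies
\[
d\Delta=O(|\Delta|+r)\,d\tau+O(|\Delta|+r^2)\,dW
\]
up to time $\theta\wedge\theta'$. Gronwall's lemma and Chebyshev's inequality give
\begin{equation}\label{Delta}
\E|\Delta_{\theta\wedge\theta'}|^2\le Cr^6,\qquad\P(\theta'<\theta)\le Cr^6/\delta^2\le Cr .
\end{equation}
By \eqref{v2}, $\E\int_0^{\theta\wedge\theta'}|p_\tau|^2d\tau\le C$. Since $|\Ac v|\le C(1+|p|)$, it follows that $|\E v_{\theta\wedge\theta'}-\tilde v(z)|\le Cr$. Therefore
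\begin{equation}\label{mean}
|\tilde v(z)-\E\tilde v(\xi_\theta)|\le C(r+\Lambda r^3)\le C\Lambda^{-1/5}.
\end{equation}

\textbf{Step 2: decay of the oscillation.} Let $\omega(r)$ be the oscillation over $Q_r$ of one component of $\tilde v$. On a closed subset $E$ of $\delta_{r/R}K_*$ of at least half its measure, this component stays on one side of the midpoint of its range over $Q_r$. Apply \eqref{mean} with $z\in Q_{r/R}$, taking for $\theta$ the first time at which $\xi$ visits $E$ or leaves $Q_r$. Proposition \ref{P:hit} gives
\[
\omega(r/R)\le(1-p_0/2)\,\omega(r)+C\Lambda^{-1/5}.
\]
Iterating from $\Lambda^{-2/5}$ down to $r=\Lambda^{-9/20}$, we obtain $\omega(r)\le C\Lambda^{-\gamma}$ for some $\gamma\in(0,1/20]$.

Now take this $r$, take $z=0$, and put $h=1/\Lambda$. The process $\xi$ leaves $Q_r$ before time $h$ with probability at most $Ch/r^2=C\Lambda^{-1/10}$. Together with \eqref{Delta}, this gives
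\begin{equation}\label{osc}
\E|v_{h\wedge\theta'}-v(t,x)|^2\le C\big(\Lambda^{-2\gamma}+\Lambda^2r^6+\Lambda^{-1/10}\big)\le C\Lambda^{-2\gamma}.
\end{equation}

\textbf{Step 3: the pointwise bound.} Apply Lemma \ref{L:bern} on $[t,t+h]$ with
\[
v_0=v(t,x),\qquad\kappa=C\Lambda,\qquad\lambda_1(t+\tau)=c(h-\tau),\qquad\lambda_2=h^3,
\]
where $c$ is a small constant. By the first bound in \eqref{Theta}, $\Ac\Psi\ge-C$. Moreover $\Psi\le C\Lambda$, and at time $t+h$ we have $\Psi\le|v-v_0|^2+h$. An eighth moment bound gives $\P(\theta'<h)\le Ch^4/\delta^8=C\Lambda^{-2}$. By It\^o's formula and \eqref{osc},
\[
ch|p(t,x)|^2+Nc^2h^2|q(t,x)|^2\le\Psi(t,x)\le C\Lambda^{-2\gamma}+C\Lambda^{-1}.
\]
This is the claim.
\end{proof}

\subsection{Global smoothness}

\begin{proof}[Proof of Theorem \ref{T:global}]
Let $v=(u^\epsilon,Du^\epsilon)$ and $\Lambda(t)=1+\sup_{[t,T]\times\R^d}|Dv|$. By Lemma \ref{L:std}, $|v|\le K$ and $\Lambda(T-\tau_*)\le C$, and it suffices to bound $\Lambda(0)$ uniformly in $\epsilon$.

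Let $L\ge1$ be a constant to be chosen. Take $t_0<t_1\le T-\tau_*$ with $t_1-t_0\le L^{-2}$, and write $\Lambda=\Lambda(t_0)$. Suppose that $\Lambda$ exceeds a large threshold, depending on $L$ and on a bound for $\Lambda(t_1)$. Then $\Lambda^{-1/4}\le\tau_*$, so Proposition \ref{P:gain} allows $\kappa=C\Lambda^{1-\gamma}$ on $[t_0,t_1]\times\R^d$. Take
\[
v_0=0,\qquad\lambda_1=L/\Lambda,\qquad\lambda_2=cL/\Lambda^2 .
\]
The hypotheses of Lemma \ref{L:bern} hold for large $\Lambda$, because $\kappa\lambda_1\le CL\Lambda^{-\gamma}$.

We have $\lambda_2\Lambda=c\lambda_1$ and $\lambda_1\le1$. By the second bound in \eqref{Theta}, the term containing $\Theta$ is absorbed if $c$ is a small constant, independent of $L$. Hence $\Ac\Psi\ge-CL^2$. For large $\Lambda$ we also have $\Psi(t_1,\cdot)\le K^2+1$ and $\sup_{[t_0,t_1]\times\R^d}|s|\ge\Lambda/2$. The maximum principle gives
\[
cL/4\le\sup\Psi\le K^2+1+CL^2(t_1-t_0)\le K^2+1+C .
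\]
Choose $L$ so large that this is false. Then $\Lambda(t_0)$ is bounded in terms of $\Lambda(t_1)$. Finitely many steps of length $L^{-2}$ bound $\Lambda(0)$.
\end{proof}

\subsection{Interior smoothness}

\begin{proof}[Proof of Theorem \ref{T:local}]
\textbf{Step 1: an a priori estimate.} Let $v$ be a smooth solution of \eqref{S}, with $|v|\le K$, on a closed space-time ball of radius at most one on which $\Dc=\R^d$. Then $|Dv|\le C(|p|+|q|)$ there.

Let $\mathrm d(\cdot)$ be the distance to the boundary of the ball, let $z_*$ maximize $\mathrm d^4|Dv|$, and put $\Lambda=16|Dv(z_*)|$. Then $|Dv|\le\Lambda$ within distance $\mathrm d(z_*)/2$ of $z_*$. If $\mathrm d(z_*)^4\Lambda\ge4^4$, Proposition \ref{P:gain} applies at $z_*$ and gives $\Lambda\le C\Lambda^{1-\gamma}$. In either case $\mathrm d^4|Dv|\le C$.

Apply this successively to $v=(u,\dots,D^ku)$ for $k=1,2,\dots$. We conclude that all derivatives of a smooth solution are bounded in the interior in terms of bounds for $u$ and $Du$.

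\textbf{Step 2: localization.} Fix small concentric balls $\Bc\Subset\Bc'\Subset O$. After a translation in time, we may assume that $\Bc'\Subset(0,T)\times\R^d$. Cut off $b$ and $\sigma$ far from the projection of $\Bc'$ on $\R^d$. Take $\varrho=\zeta(x)I$, where $\zeta$ equals one on this projection and has compact support in the set where $\Dc=\R^d$. Then \eqref{B} holds.

Cutting off $H$ and $u$ as well, we may assume that $u$ has compact support in $(0,T)\times\R^d$, is Lipschitz in $x$, and solves the equation in \eqref{HJ} on $\Bc'$ for some smooth compactly supported $F$.

\textbf{Step 3: approximation.} Let $\chi\ge0$ be smooth with $\{\chi>0\}=\Bc$. Let $\psi_j$ be mollifications of $u$ with $|\psi_j-u|\le1/j$. Let $\pi$ be smooth and nondecreasing, with $\pi=0$ on $(-\infty,1]$ and $\pi=1$ on $[2,\infty)$. By Theorem \ref{T:global}, problem \eqref{HJ} with $g=0$ and
\[
F_j=F+N_j\big[\pi\big(j(y-\psi_j-\chi)\big)-\pi\big(j(\psi_j-\chi-y)\big)\big]
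\]
has a solution $u_j\in C_b^\infty$. If $N_j$ is large, $\psi_j+\chi+2/j$ is a supersolution and $\psi_j-\chi-2/j$ is a subsolution. Thus $|u_j-u|\le\chi+3/j$.

The penalty contributes to $\Ac'|Du_j|^2$ nonnegative multiples of $Du_j\cdot(Du_j-D\psi_j\pm D\chi)$. These are nonnegative where $|Du_j|\ge\|Du\|_\infty+\|D\chi\|_\infty$. As in Lemma \ref{L:std}, $Du_j$ is therefore bounded uniformly in $j$.

Let $L>\|F_y\|_\infty$, and suppose that the maximum $\mathsf m$ of $e^{Lt}(u_j-u)$ over $\overline\Bc$ exceeds $3e^{LT}/j$. It is attained at an interior point where $u_j>\psi_j$, so the penalty is nonnegative there. The function $u_j-\mathsf me^{-Lt}$ touches $u$ from below at this point. The supersolution property of $u$ gives $0\le(\|F_y\|_\infty-L)\mathsf me^{-Lt}$, a contradiction. The same argument applies to $u-u_j$. Hence $u_j\to u$ uniformly.

It follows that, on each compact subset of $\Bc$, the penalty vanishes for large $j$. Step 1 then bounds all derivatives of $u_j$ locally in $\Bc$, uniformly in $j$. Thus $u\in C^\infty(\Bc)$.
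\end{proof}

\section{Formation of singularities}\label{S:sing}

We now prove Theorem \ref{T:sing}, with $x_0=0$. In a suitable coordinate transverse to $\Dc(0)$, the noise moves the state by $O(t^{3/2})$ in time $t$, whereas a control moves it by an amount of order $t$. A controller starting at the origin can therefore commit at once to one of two opposite directions. This is the mechanism behind the Peano-type examples of \cite{CM}. We shall arrange that both choices are optimal. The difficulty is to keep them exactly balanced with smooth data. We first enforce the balance by a singular damping term, and then show that this term is in fact a smooth source.

\subsection{Reductions}

Suppose first that $\sigma(0)=0$. Every bracket other than $\partial_t+V_0$ itself is then a spatial field, and there are two possibilities. If H\"ormander's condition holds at $0$, the construction in the next subsections applies. Otherwise $\varrho(0)$ has rank $d$, and we argue as follows.

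Choose a compactly supported smooth matrix $\Pi(x)$ with $\Pi\varrho^\top=I$ near $0$, and let $F=\sqrt{1+|\Pi z|^2}+b\cdot\Pi z$. Near $0$ the equation reads
\[
\partial_tu=-\tfrac12\tr(\sigma\sigma^\top D^2u)+\sqrt{1+|Du|^2},
\]
and $\sigma\sigma^\top$ vanishes to second order at $0$. Take $T=1$, $Dg(0)=0$ and $D^2g(0)=-LI$. Suppose that $u$ is smooth for $0<t<1$. By Lemma \ref{L:std} it is smooth up to $t=1$. Differentiating once shows that $Du(t,0)=0$ for all $t$. Differentiating twice shows that $P=D^2u(t,0)$ satisfies $P'=P^2+O(|P|)$. Hence $\theta(s)=-\tr P(1-s)$ satisfies
\[
\theta'\ge\theta^2/(2d)-C,\qquad\theta(0)=Ld,
\]
with $C$ independent of $L$. For large $L$ it blows up before $s=1$, a contradiction.

Suppose next that $\varrho(0)$ has rank $d$ and, say, $V_1(0)\ne0$. Adding a term $\vartheta(x)\cdot z$ to $F$, with $\vartheta\in C_c^\infty$, replaces $V_0$ near $0$ by any vector field we like. In coordinates in which $V_1=\partial_1$, the choice $\sum_{k\ge2}x_1^{k-1}\partial_k$ makes H\"ormander's condition hold at $0$.

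We may thus assume H\"ormander's condition at $0$. Choose $e\in\R^\ell$ such that the field $Y=\varrho e$ satisfies $Y(0)\notin\Dc(0)$. Put
\[
\Ac_\alpha=\partial_t+\Lc+\alpha Y,\qquad|\alpha|\le1 .
\]
After shrinking $e$, both $\Ac_1$ and $\Ac_{-1}$ satisfy H\"ormander's condition near $0$. Fix a smooth even convex function $H$ on $\R$ with $H(z)=|z|$ for $|z|\ge1/2$. Then $|z|\le H(z)\le\max(|z|,1/2)$ and $|H'|\le1$. Set
\[
\Nc[w]=\partial_tw+\Lc w-H(Yw).
\]
We shall produce the singularity at $t=0$ for a problem posed on $(-1,T)$. A translation in time then gives the theorem.

\subsection{The damped equation and a barrier}

There is a quadratic polynomial $\phi$ such that, at the origin,
\[
\phi=V_i\phi=V_iV_j\phi=0\quad(1\le i,j\le m),\qquad Y\phi=1 .
\]
Indeed, take $l\perp\Dc(0)$ with $l\cdot Y(0)=1$. The matrix $(l\cdot V_i\sigma_j(0))_{ij}$ is symmetric and vanishes on $\ker\sigma(0)$. It therefore equals $-\sigma(0)^\top S\sigma(0)$ for some symmetric $S$. Take $\phi=l\cdot x+\frac12x^\top Sx$.

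For small $T_0\le1$ there are $u_\pm\in C_b^\infty([0,T_0]\times\R^d)$ such that $\Ac_{\pm1}u_\pm=0$ and $u_\pm(0,\cdot)$ has the same $2$-jet at the origin as $\mp\phi$. To see this, solve the linear equation with terminal value a quadratic polynomial times a fixed cutoff. The linear map from this polynomial to the $2$-jet at $(0,0)$ tends to the identity as $T_0\to0$, so it is onto for small $T_0$.

Define
\[
\psi=\tfrac12(u_--u_+),\qquad U=\min(u_+,u_-)=\tfrac12(u_++u_-)-|\psi|,
\]
and, for $t>0$,
\[
G=t^{-4/5}|x|^2+t^{-8/5}|V\psi|^2,\qquad\lambda=t^{-1/10},\qquad\nu=t^{11/10}.
\]
A smooth approximation of $U$ from below is
\[
w_0=\tfrac12(u_++u_-)-\nu\log\big(2\cosh(\psi/\nu)\big)=U-\nu\log\big(1+e^{-2|\psi|/\nu}\big).
\]
Let $\Gamma=t^{-2}\chi_1(G)\chi_2(\psi/t)$, where the smooth cutoffs $0\le\chi_i\le1$ are such that
\[
\Gamma=t^{-2}\ \text{ on }\{G\le1,\ |\psi|\ge t/20\},\qquad\operatorname{supp}\Gamma\subset\{G\le3/2,\ |\psi|\ge t/40\}.
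\]
Both $\Gamma$ and $\Gamma U$ are smooth for $t>0$, and each of their derivatives is bounded by a power of $1/t$. For $T\le T_0$, let $u$ be the viscosity solution of
\begin{equation}\label{damped}
-\Nc[u]+\Gamma(u-U)=0\quad\text{in }(0,T)\times\R^d,\qquad u(T,\cdot)=g:=w_0(T,\cdot).
\end{equation}
This problem is admissible on every interval $[\tau,T]$ with $\tau>0$.

\begin{Lemma}\label{L:barrier}
If $T$ is small enough, then on $\{G\le2\}$,
\[
0\le U-u\le\nu e^{-2\lambda|\psi|/t}+Ce^{-\lambda/10}.
\]
\end{Lemma}

\begin{proof}
Since $H(z)\ge|z|$, we have $\Nc[u_\pm]\le0$. So $U$ is a viscosity supersolution of \eqref{damped}, and $u\le U$. For large $C$ the function $-C-(T-t)/2$ is a subsolution. Hence $U-u\le C_0$, with $C_0\ge1$ independent of $T$. Put
\[
w_1=C_0\,e^{\lambda(G-3)/10}.
\]
We show that $w_0-w_1$ is a subsolution in $\Omega=\{0<t\le T,\ G\le3\}$. Below, $o(1)$ is uniform in $\Omega$ as $T\to0$.

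\textbf{Estimate for $w_1$.} In $\Omega$ we have $|V\psi|\le Ct^{4/5}$ and $|x|+|\psi|+|VV\psi|\le Ct^{2/5}$. Consequently
\[
|VG|^2\le Ct^{-4/5},\qquad\Ac_\alpha G\le-\frac{4G}{5t}+Ct^{-4/5},
\]
and therefore, for $|\alpha|\le1$,
\begin{equation}\label{w1}
\Ac_\alpha w_1\le\frac{\lambda w_1}{10t}\Big(-\frac45G+\frac3{10}+o(1)\Big).
\end{equation}

\textbf{Estimate for $w_0$.} By symmetry it suffices to consider $\psi\ge0$. Write $w_0=u_+-\nu k(\eta)$, where $\eta=\psi/\nu$ and $k(\eta)=\log(1+e^{-2\eta})$. Put $\omega=-k'(\eta)\in(0,1]$. Then
\[
e^{-2\eta}\le\omega\le2e^{-2\eta},\qquad k\le\omega,\qquad k''\le2\omega .
\]
Since $\Ac_1\psi=Yu_-=1+o(1)$ and $|V\psi|^2/\nu=o(1)$,
\[
\Ac_1w_0=\omega\,\Ac_1\psi-\frac{k''}{2\nu}|V\psi|^2-\nu'(k+\eta\omega)\ge\omega\Big(1-o(1)-\frac{11\psi}{10t}\Big).
\]
Next, $z=Yw_0=-1+\omega+o(1)$, so
\[
H(z)+z\le(z+\tfrac12)^+\le(\tfrac12+o(1))\,\omega .
\]
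For the last inequality, note that $(z+\frac12)^+=0$ unless $\omega\ge1/3$. As $\Nc[w_0]=\Ac_1w_0-(H(z)+z)$, we obtain
\[
\Nc[w_0]\ge\omega\Big(\frac12-o(1)-\frac{11|\psi|}{10t}\Big).
\]
If $|\psi|\le t/4$, this is at least $\omega/5$. If $|\psi|\ge t/4$, it is at least $-2e^{-\lambda/2}/t$, while $w_1\ge e^{-3\lambda/10}$. In particular, $\Nc[w_0]\ge-w_1$ throughout $\Omega$.

\textbf{Conclusion.} We have $\Nc[w_0-w_1]\ge\Nc[w_0]-\max_{|\alpha|\le1}\Ac_\alpha w_1$ and $w_0\le U$. It is thus enough to check that
\[
\Nc[w_0]-\Ac_\alpha w_1+\Gamma w_1\ge0 .
\]
There are three cases.
\begin{itemize}
\item If $G\ge1$, then \eqref{w1} gives $\Ac_\alpha w_1\le-w_1$.
\item If $G\le1$ and $|\psi|\ge t/20$, then $\Ac_\alpha w_1\le\lambda w_1/t$ and $\Gamma=t^{-2}\ge1+\lambda/t$.
\item If $G\le1$ and $|\psi|\le t/20$, then $\Nc[w_0]\ge e^{-\lambda/10}/5$, whereas $\Ac_\alpha w_1\le C_0\lambda t^{-1}e^{-\lambda/5}$.
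\end{itemize}
So $w_0-w_1$ is a subsolution. It lies below $u$ where $t=T$ or $G=3$. By comparison it lies below $u$ in $\Omega$, which proves the lemma.
\end{proof}

\subsection{From the damping term to a smooth source}

Fix $T$ as in Lemma \ref{L:barrier}. We use the following consequence of H\"ormander's condition; see \cite{H67} and \cite[Section 22.2]{H85}. Let $P=\Ac_{\pm1}$. Near the origin, $P+c$ is hypoelliptic for every smooth function $c$. Moreover there is $\epsilon>0$ such that, for every real $s$ and every smooth $w$ supported in a fixed neighbourhood of the origin,
\begin{equation}\label{kohn}
\|w\|_{H^{s+\epsilon}}+\sum_{i=1}^m\|V_iw\|_{H^{s+\epsilon}}\le C_s\big(\|Pw\|_{H^s}+\|w\|_{H^s}\big).
\end{equation}

\begin{Lemma}\label{L:flat}
The function $f=\Gamma(U-u)$ is smooth for small $t>0$. Each of its derivatives is $O(t^k)$ as $t\to0$, for every $k$, uniformly in $x$.
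\end{Lemma}

\begin{proof}
Let $H^*$ be the convex conjugate of $H$, which is bounded and continuous on $[-1,1]$. By \cite{FS}, $u(t,x)$ is the infimum, over controls $|\alpha_s|\le1$, of
\[
\E\Big[\int_t^Te^{-\int_t^s\Gamma(r,X_r)dr}\big(H^*(\alpha_s)+(\Gamma U)(s,X_s)\big)ds+e^{-\int_t^T\Gamma(r,X_r)dr}g(X_T)\Big],
\]
where $dX=(b+\alpha Y)(X)ds+\sigma(X)dW$ and $X_t=x$. For a fixed control, differentiate this expression twice in $x$. Since $\Gamma\ge0$, the result is bounded by $Ct^{-N}$ for some $N$, uniformly in the control. Hence $u(t,\cdot)$ is semiconcave with constant $Ct^{-N}$.

Let $(t,x)\in\operatorname{supp}\Gamma$ with $t$ small, and suppose that $\psi(t,x)>0$; the other sign is symmetric. On the space-time ball of radius $t^2$ around this point, $G<2$ and $\psi>t/80$. By Lemma \ref{L:barrier}, the function $w=u-u_+$ satisfies $|w|\le Ce^{-c\lambda(t)}$ on this ball. By semiconcavity, on the concentric ball of half the radius,
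\[
|Dw|\le C\big(e^{-c\lambda}/h+t^{-N}h\big)\qquad\text{for }0<h\le t^2/4 .
\]
With $h=t^{N+3}$, the right-hand side tends to zero. Every test function $\varphi$ for $u$ in the smaller ball therefore has $Y\varphi<-1/2$ at the contact point, and $H$ is linear in this range. So
\[
\Ac_1w=\Gamma w
\]
there in the viscosity sense. For linear equations with smooth coefficients, continuous viscosity solutions are distributional solutions \cite{Ish}. By hypoellipticity, $w$ is smooth.

For a cutoff $\zeta$ supported in the smaller ball, put $M_s(\zeta)=\|\zeta w\|_{H^s}+\sum_i\|V_i(\zeta w)\|_{H^s}$. If $\zeta'=1$ near the support of $\zeta$, then
\[
\Ac_1(\zeta w)=(\zeta\Gamma+\Ac_1\zeta)\,\zeta'w+\sum_i(V_i\zeta)\,V_i(\zeta'w).
\]
For cutoffs at scale $t^2$, \eqref{kohn} thus gives $M_{s+\epsilon}(\zeta)\le C_st^{-N_s}M_s(\zeta')$. We start from $M_{-1}(\zeta')\le C\|\zeta'w\|_{L^2}\le Ce^{-c\lambda}$. After finitely many iterations, any given derivative of $w$ at $(t,x)$ is bounded by a power of $1/t$ times $\exp(-ct^{-1/10})$. The same is then true of $f=-\Gamma w$.
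\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sing}]
Let $\chi(t)$ be a smooth cutoff, equal to one near $t=0$ and supported in the range of times covered by Lemma \ref{L:flat}. Define
\[
F(t,x,y,z)=H(e\cdot z)-\chi f+(1-\chi)\,\Gamma\,(y-U)\qquad\text{for }0<t\le T,
\]
and $F=H(e\cdot z)$ for $-1\le t\le0$. By Lemma \ref{L:flat}, the data $(F,g)$ are admissible on $[-1,T]$. The function $F$ is convex in $z$. By uniqueness, the corresponding solution agrees with $u$ for $t>0$, and we still denote it by $u$.

Fix $\xi\in\R^d$. As $t\downarrow0$ we have $G(t,t\xi)\to0$, so Lemma \ref{L:barrier} gives $u(t,t\xi)=U(t,t\xi)+o(t)$. Hence $u(0,0)=0$ and
\[
\lim_{t\downarrow0}\frac{u(t,t\xi)}t=\tfrac12\partial_t(u_++u_-)(0,0)-\big|\partial_t\psi(0,0)+l\cdot\xi\big| .
\]
Since $l\ne0$, this is not an affine function of $\xi$. Therefore $u$ is not differentiable at $(0,0)$.
\end{proof}

\end{document}
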